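\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\St}{\mathfrak{S}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\INT}{Int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Oscillatory functions in o-minimal structures]{Integration of Oscillatory Functions in O-minimal Structures}
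\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the absolutely convergent oscillatory integrals whose phase and amplitude are definable in a \emph{natural} o-minimal structure form a class stable under parametric integration, pointwise limits and the Fourier--Plancherel transform. This was known for the globally subanalytic structure. The theorem allows phases built from real powers, quasianalytic Denjoy--Carleman functions or multisummable functions, and it also applies to the semialgebraic structure. We then show that stability fails in every o-minimal structure which is not polynomially bounded, and in some which are.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper extends the theorem of Cluckers, Comte, Miller, Rolin and Servi \cite{CCMRS} on the integration of oscillatory functions from subanalytic geometry to a large family of o-minimal structures. It also shows that the theorem cannot be extended to all o-minimal structures, or even to all polynomially bounded ones. We begin with the setting.

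\begin{defn}
Let $\St$ be an o-minimal expansion of the real field (see \cite{vdD}). \textbf{\emph{Definable}} means definable in $\St$ with real parameters. The structure is \textbf{\emph{polynomially bounded}} if every definable function of one variable is eventually bounded by a polynomial. Its \textbf{\emph{field of exponents}} $K$ consists of the $\kappa\in\RR$ such that $t\mapsto t^\kappa$ is definable on $(0,+\infty)$.

A \textbf{\emph{system}} $\F$ assigns to each definable set $X$ a $\CC$-algebra $\F(X)$ of functions on $X$. It is \textbf{\emph{stable under integration}} if $\int f(x,y)\dd y$ belongs to $\F(X)$ whenever $f\in\F(X\times\RR^n)$ and $f(x,\cdot)\in L^1(\RR^n)$ for every $x\in X$.
\end{defn}

The problem is to describe the smallest system which is stable under integration and contains $h\e^{\ii\phi}$ for all real definable functions $h,\phi$. Such a system must contain the linear combinations of the absolutely convergent integrals
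\begin{equation}\label{eq:intro}
x\longmapsto\int_{\RR^n}h(x,z)\,\e^{\ii\phi(x,z)}\dd z ,
\end{equation}
and the question is whether it contains anything else. A function of this kind may be integrable in some of its variables only because of cancellations. Fubini's theorem then does not apply, and each new integration could enlarge the class.

The known results come from the structure $\RR_\an$ of globally subanalytic sets. Integrals of subanalytic functions were described in \cite{LR,CLR}. Cluckers and Miller \cite{CM} proved stability for the constructible functions, that is, the polynomials in subanalytic functions and their logarithms, and Kaiser \cite{Kai} found a smaller stable class containing the semialgebraic functions. The oscillatory problem was solved in \cite[Theorem 2.12]{CCMRS}. Complex powers of subanalytic functions were treated in \cite{CCRS}, and Cluckers, Comte and Servi \cite{CCS} combined them with subanalytic phases. The last result is the most general one we know. These works rely on the convergent series in the subanalytic preparation theorem, and they do not cover a phase as simple as $xz^{\sqrt2}-z$.

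Our main result (Theorem \ref{thm:main}) is that the integrals \eqref{eq:intro} span a stable system whenever $\St$ is \emph{natural}. Complex powers may be allowed in the amplitude. Roughly, a polynomially bounded structure is natural if the exponents in the asymptotic expansions of its functions do not accumulate at a finite value; see Definition \ref{def:natural}. By Proposition \ref{prop:examples}, the following structures are natural:
\begin{itemize}
\item the real field, $\RR_\an$, and the expansions $\RR_\an^K$ of $\RR_\an$ by power functions \cite{Mi2};
\item the structures generated by quasianalytic Denjoy--Carleman classes \cite{RSW};
\item the structures generated by multisummable series \cite{DS00} and by multisummable generalized series \cite{RSS};
\item the structure of \cite{KRS}, which defines the transition maps at non-resonant hyperbolic singularities.
\end{itemize}

One would like to remove the hypothesis on $\St$, or at least to assume only polynomial boundedness. Neither is possible (Theorem \ref{thm:obstr}). If $\St$ is not polynomially bounded, the smallest stable system contains every function of finite Baire class. The single phase $t\log u$ is responsible, so the subanalytic phases of \cite{CCMRS} cannot be replaced by constructible ones either. We also construct a polynomially bounded structure for which stability fails. We do not claim that naturality is necessary. In particular, we leave open the case of the structure $\RR_{\an^*}$ of \cite{DS98}, which is not natural.

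The idea of isolating absolutely convergent integrals and of integrating the other terms by parts comes from \cite{CCMRS}, and expansions like those of Theorem \ref{thm:exp} were obtained for $\RR_\an$ in \cite{CCS}. Our proof uses neither convergent series nor resolution of singularities. We work at one type at a time, in the spirit of the valuation-theoretic methods of \cite{DS02,HK}, and conclude by compactness. At each type, an integral is either negligible or reduces to integrals in fewer variables.

\section{Notation, main results and layout}

Fix a $K$-vector subspace $\Lambda$ of $\CC$ containing $K$. The main cases are $\Lambda=K$ and $\Lambda=\CC$.

\begin{defn}
A \textbf{\emph{generator}} on a definable set $X$ is a function
\[
a=c\,h\,\prod_j g_j^{s_j}\,\prod_j\log f_j\;\e^{\ii\phi},
\]
where the products are finite, $c\in\CC$, $s_j\in\Lambda$, and $h,g_j,f_j,\phi$ are real definable functions with $g_j,f_j>0$. We call these functions the \textbf{\emph{data}} of $a$.
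\end{defn}

\begin{defn}
For $f\colon X\times\RR^n\to\CC$, put $\INT(f,X)=\{x\in X: f(x,\cdot)\in L^1(\RR^n)\}$. Let $\I(X)$ be the set of finite sums of functions
\[
x\longmapsto\int_{\RR^n}a(x,z)\dd z,
\]
where $n\ge0$ and $a$ is a generator on $X\times\RR^n$ with $\INT(a,X)=X$.
\end{defn}

Generators are stable under products, composition with definable maps and extension by zero. By Fubini's theorem the same holds for $\I$. Thus $\I$ is a system, and membership in $\I(X)$ can be checked on the parts of a finite definable partition of $X$.

\begin{defn}\label{def:natural}
Let $M$ be an elementary extension of $\St$, and let $r\in M$ be larger than every real number. Suppose that every element of $M$ is bounded by a power of $r$. For $f\in M$ put
\[
\deg f=\inf\{q\in\QQ:|f|\le r^q\}\in\RR\cup\{-\infty\}.
\]
Then $-\deg$ is a valuation, with ring $O=\{\deg\le0\}$, and we give $M$ the valuation topology. A \textbf{\emph{coefficient field}} is an elementary substructure $\kk$ of $M$ such that $\RR\subseteq\kk\subseteq O$ and $\kk$ maps onto the residue field of $O$.

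We call $\St$ \textbf{\emph{natural}} if it is polynomially bounded and the following holds for all such $M,r,\kk$: every closed subfield of $M$ which contains $\kk$, and is stable under $f\mapsto|f|^\kappa$ for $f\ne0$ and $\kappa\in K$, is stable under all definable functions.
\end{defn}

\begin{thm}[Stability under integration]\label{thm:main}
Suppose that $\St$ is natural, and let $f\in\I(X\times\RR^n)$. Then there is $F\in\I(X)$ such that
\[
F(x)=\int_{\RR^n}f(x,y)\dd y\qquad\text{for all }x\in\INT(f,X).
\]
\end{thm}

\begin{cor}
If $\St$ is natural, then $\I$ is the smallest system stable under integration which contains $h$, $g^s$ and $\e^{\ii\phi}$ for all definable $h,\phi$, all definable $g>0$ and all $s\in\Lambda$.
\end{cor}

\begin{proof}
Since $\log f=\int_1^f\mathrm{d}\tau/\tau$, every such system contains all generators, and hence contains $\I$. By Theorem \ref{thm:main}, $\I$ is such a system.
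\end{proof}

\begin{rems}\
\begin{enumerate}
\item If $\Lambda=K$, the same formula for the logarithm shows that $\I$ is spanned by the integrals \eqref{eq:intro}.
\item Let $\St=\RR_\an$. For $\Lambda=\QQ$, the system $\I$ is the system $\mathcal C^{\exp}$ of \cite{CCMRS}, by Proposition 2.19 there, and we recover \cite[Theorem 2.12]{CCMRS}. For $\Lambda=\CC$ it is the system $\mathcal C^{\CC,\mathcal F}$ of \cite{CCS}, which has the same minimality property. The meromorphic dependence on the exponents, also studied in \cite{CCS}, is not considered here.
\item If one starts from generators with $\phi=0$, no phase appears in the proof. So, for natural $\St$, the linear combinations of integrals of definable functions are themselves stable under integration. This is the analogue of the main result of \cite{CM}.
\end{enumerate}
\end{rems}

\begin{thm}[Obstructions]\label{thm:obstr}\
\begin{enumerate}
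\item If $\St$ is not polynomially bounded, then $\I$ is not stable under integration. The smallest stable system containing $\I$ contains all functions of finite Baire class on each $\RR^m$.
\item There is a polynomially bounded o-minimal structure for which $\I$ is not stable under integration, for any choice of $\Lambda$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main} will follow from an expansion in one large variable. It is essential that the coefficients of this expansion lie in $\I$.

\begin{defn}
A \textbf{\emph{tail}} over $X$ is a set $\{(x,r)\in X\times\RR:r\ge\rho(x)\}$ with $\rho\ge2$ definable. An \textbf{\emph{elementary function}} is a function
\[
c(x)\,r^\alpha(\log r)^\ell\,\e^{\ii P(x,r)},\qquad P(x,r)=\sum_\beta p_\beta(x)r^\beta,
\]
where $c\in\I(X)$, $\alpha\in\Lambda$, $\ell\in\NN$, the sum runs over finitely many positive $\beta\in K$, and the $p_\beta$ are definable.

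A function is \textbf{\emph{$N$-negligible}} if it is a finite sum of integrals $\int a(x,r,z)\dd z$ of generators, each satisfying
\[
\int|a(x,r,z)|\dd z\le C(x)\,r^{-N}
\]
on some tail, for some function $C\colon X\to\RR$. It is \textbf{\emph{$N$-expandable}} if on some tail it is the sum of finitely many elementary functions and an $N$-negligible function. It is \textbf{\emph{expandable}} if it is $N$-expandable for every $N\in\NN$.
\end{defn}

\begin{thm}[Expansion]\label{thm:exp}
Suppose that $\St$ is natural. Let $\Omega$ be a tail over $X$, and let $a$ be a generator on $\Omega\times\RR^n$ with $\INT(a,\Omega)=\Omega$. Then $\int a(x,r,z)\dd z$ is expandable. In particular, every element of $\I(X\times\RR)$ is expandable.
\end{thm}

\begin{prop}[Limits]\label{prop:lim}
Suppose that $\St$ is natural, and let $f\in\I(X\times\RR)$. There are $g,h_1,\dots,h_l\in\I(X)$ such that $f(x,r)$ has a finite limit as $r\to+\infty$ if and only if $h_1(x)=\dots=h_l(x)=0$, in which case the limit is $g(x)$.
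\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $f=\sum_j\int a_j(x,y,z)\dd z$. By Lemma \ref{lem:bound} there is a definable function $C$ such that $\int|a_j(x,y,z)|\dd z\le C(x,y)$ for all $j$. Put
\begin{equation}\label{eq:exh}
B_{x,r}=\{y\in\RR^n:|y|\le r,\ C(x,y)\le r\}.
\end{equation}
By the Fubini--Tonelli theorem, $(x,r)\mapsto\int_{B_{x,r}}f(x,y)\dd y$ belongs to $\I(X\times\RR)$. The sets $B_{x,r}$ increase to $\RR^n$, so for $x\in\INT(f,X)$ this function tends to $\int f(x,y)\dd y$. Proposition \ref{prop:lim} provides $F$.
\end{proof}

Section \ref{s:def} recalls some known results, verifies the examples and prepares definable functions in a natural structure. Section \ref{s:int} contains two lemmas on integrals. Generators are prepared in Section \ref{s:gen}, and Theorem \ref{thm:exp} is proved in Section \ref{s:proof}. In Section \ref{s:lim} we deduce Proposition \ref{prop:lim} and treat the Fourier--Plancherel transform. Section \ref{s:obstr} proves Theorem \ref{thm:obstr}. The steps leading to the main theorem are as follows.
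\[
\begin{array}{ccccc}
\text{Lemma \ref{lem:prep}}&\longrightarrow&\text{Proposition \ref{prop:prep}}&&\text{Theorem \ref{thm:main}}\\
&&\downarrow&&\uparrow\\
\text{Lemmas \ref{lem:bound}, \ref{lem:prim}}&\longrightarrow&\text{Theorem \ref{thm:exp}}&\longrightarrow&\text{Proposition \ref{prop:lim}}
\end{array}
\]

\section{Preparation of definable functions}\label{s:def}

We use cell decomposition and definable choice freely. We write $L\langle t\rangle$ for the definable closure of $L\cup\{t\}$. It is an elementary substructure. Independence, bases and rank refer to definable closure.

\begin{fact}\label{fact}\
\begin{enumerate}
\item \textup{\cite{Mi1}} If $\St$ is not polynomially bounded, it defines the exponential function.
\item \textup{\cite{DS02}} Let $\St$ be polynomially bounded, and let $f_1,\dots,f_l$ be definable functions on $\RR^m\times\RR$. There is a finite definable partition of $\RR^{m+1}$ such that on each part
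\[
f_j(x,y)=a_j(x)\,|y-\theta(x)|^{\kappa_j}u_j(x,y),
\]
with $a_j,\theta$ definable, $y\neq\theta(x)$, $\kappa_j\in K$ and $\frac12<u_j<2$.
\item \textup{\cite[(2.12)]{DL}} Let $\St$ be polynomially bounded, and let $M,r,O$ be as in Definition \ref{def:natural}. Every elementary substructure of $M$ lying between $\RR$ and $O$ is contained in a coefficient field.
\end{enumerate}
\end{fact}

In (3), the ring $O$ is $T$-convex in the sense of \cite{DL} because continuous definable functions on $\RR$ are bounded by polynomials. By (2), a definable function on $X\times\RR$ is bounded by a fixed power of $r$ on some tail.

Rolin and Servi \cite{RS} attach a polynomially bounded structure $\RR_{\mathcal A}$ to each generalized quasianalytic class $\mathcal A$. Every germ in such a class has an associated generalized power series. One says that the class has \emph{natural supports} if, in each of these series, each variable occurs with only finitely many exponents below any given bound. The structures of \cite{RSW,DS00,RSS,KRS} come from classes with natural supports.

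\begin{prop}\label{prop:examples}
The real field, the structures $\RR_\an^K$, and the structures $\RR_{\mathcal A}$ with $\mathcal A$ having natural supports, are natural.
\end{prop}

\begin{proof}
Let $L\supseteq\kk$ be a closed subfield of $M$ stable under powers. The field $M$ is henselian, and the root in Hensel's lemma is the limit of Newton's iteration, so $L$ is henselian. It has a real closed residue field and a divisible value group, so it is real closed. This settles the case of the real field.

In $\RR_{\mathcal A}$, every definable function is piecewise a composition of field operations, roots and functions of the class restricted to unit boxes \cite[Corollary 5.3]{RS}. So we must show that $f(b)\in L$ when $f$ is in the class and $b$ is a point of the box with coordinates in $L$. By the axioms of \cite[Section 2.2]{RS}, we may move the standard part of $b$ to the origin, change signs, and omit the coordinates which vanish. Then $f$ is a germ of the class at the origin of $[0,+\infty)^m$, and $b_1,\dots,b_m$ are positive infinitesimals. We use induction on $m$, the case $m=0$ being clear.

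Suppose that $\deg b_i<0$ for some $i$. The class is stable under monomial division and under setting a variable equal to zero. Since supports are natural, finitely many applications of these operations give, for each $N$,
\[
f(x)=\sum_{\alpha<N}x_i^\alpha f_\alpha(x)+O(x_i^N).
\]
Here the sum is finite, $\alpha\in K$, and the $f_\alpha$ are germs of the class which do not depend on $x_i$. By induction $f_\alpha(b)\in L$, so $f(b)$ is a limit of elements of $L$.

Otherwise all $b_i$ have degree $0$. Write $b=b^0+e$, with $b^0\in\kk^m$ and $\deg e_i<0$. The $b_i^0$ are again positive infinitesimals. The germs of the class are $C^1$ on the open quadrant and stable under $x_i\partial/\partial x_i$, so $f$ is $C^N$ near $b^0$ for every $N$. Let $T_N$ be its Taylor polynomial of degree $N-1$ at $b^0$, whose coefficients lie in $\kk$. There are positive $C,\eta\in\kk$ such that $|f(b^0+v)-T_N(v)|\le C|v|^N$ for $|v|<\eta$. This statement transfers to $M$ and applies to $v=e$. Hence $f(b)=\lim_N T_N(e)\in L$.

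In $\RR_\an^K$, definable functions are piecewise compositions of field operations, powers and restricted analytic functions \cite{Mi2}, and the same argument applies.
\end{proof}

Naturality will be used only through the next lemma. The choice of the centre in its second case goes back to Kaplansky \cite{Kap}.

\begin{lem}\label{lem:prep}
Suppose that $\St$ is natural, and let $M,r,\kk$ be as in Definition \ref{def:natural}. Let $M=L\langle t\rangle$, where $L\supseteq\kk$ is an elementary substructure and $t\notin L$. Let $N\in\NN$ and finitely many elements of $M$ be given. After replacing $t$ by $|t-c|$ for a suitable $c\in L$, each of these elements can be written as
\[
\sum_\beta c_\beta t^\beta+e,\qquad \deg e<-N,
\]
where the sum is finite, $\beta\in K$, $c_\beta\in L^\times$, and the degrees of the summands are pairwise distinct, and nonzero for $\beta\ne0$. If $L=\kk$ and $t=r$, one can take $c=0$.
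\end{lem}

\begin{proof}
The set $\deg L^\times$ is a $K$-vector subspace of $\RR$. We define a ring $A\subseteq M$ in each of two cases.

\emph{Case 1: $\deg(t-c)\notin\deg L^\times$ for some $c\in L$.} This holds with $c=0$ if $L=\kk$ and $t=r$. Replace $t$ by $|t-c|$, and let $A$ be the ring of finite sums $\sum c_\beta t^\beta$. The conditions on the degrees of the summands are automatic. Call the elements $c_\beta t^\beta$ monomials.

\emph{Case 2: there is no such $c$.} The fields $L$ and $M$ have the same residue field, so $\{\deg(t-c):c\in L\}$ has no least element. Let $A=L[t]$, and call the elements of $L^\times$ monomials. For every nonzero $Q\in L[T]$ we have
\begin{equation}\label{eq:kap}
\deg\bigl(Q(t)-Q(c)\bigr)<\deg Q(t)
\end{equation}
for all $c\in L$ which are close enough to $t$. Indeed, $L$ is real closed, so it suffices to consider $Q=T-b$ and $Q=(T-b)^2+b'^2$. For these, \eqref{eq:kap} holds once $\deg(t-c)<\deg(t-b)$.

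In both cases, every nonzero element of the closure $\overline A$ is $m(1+e)$, where $m$ is a monomial, $e\in\overline A$ and $\deg e<0$. For $\kappa\in K$ we have $|m|^\kappa\in A$, and $(1+e)^\kappa$ is a limit of polynomials in $e$ by Taylor's formula. So $\overline A$ is a field stable under powers. By naturality, $\overline A=M$. This finishes Case 1.

In Case 2, approximate the given elements by polynomials $Q(t)$, and write $Q(t)=\sum_j Q^{(j)}(c)(t-c)^j/j!$. By \eqref{eq:kap}, for $c$ close enough to $t$ the nonzero summands have degrees $\deg Q^{(j)}(t)+j\deg(t-c)$. The required conditions exclude finitely many values of $\deg(t-c)$, and infinitely many values are available.
\end{proof}

\section{Integrating generators}\label{s:int}

In this section $\St$ is only assumed to be polynomially bounded.

\begin{lem}\label{lem:bound}
Let $a$ be a generator and $g\ge1$ a definable function on $X\times\RR^n$. Then $\INT(a,X)$ is definable. Moreover, there are $\delta>0$ and a definable function $C$ such that
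\[
\int|a(x,z)|\,g(x,z)^\delta\dd z\le C(x)\qquad\text{for all }x\in\INT(a,X).
\]
\end{lem}

\begin{proof}
Write each $|\log f_j|$ as the integral of $1/\tau$ over the interval between $1$ and $f_j$. By Tonelli's theorem it suffices to treat functions $a=h\prod g_j^{s_j}$ with $h\ge0$ and arbitrary real $s_j$. For these we use induction on $n$. The case $n=0$ is clear.

Write $z=(z',t)$. Apply Fact \ref{fact}(2) and cell decomposition, then translate and reflect $t$. We may assume that $a$ vanishes outside a set
\[
\{(x,z')\in D,\ u(x,z')<t<v(x,z')\},\qquad 0\le u<v\le+\infty,
\]
on which $a$ and $g$ are within constant factors of $b\,t^{\lambda-1}$ and $d\,t^\mu$. Here $b(x,z')>0$ has the same form as $a$, and $d(x,z')>0$ is definable. We may also assume that each of the conditions $u=0$, $v=+\infty$ and $v\le2u$ holds everywhere or nowhere on $D$.

If $\int_u^vt^{\lambda-1}\dd t$ diverges, then $a(x,\cdot)$ is integrable exactly when $D_x$ has empty interior. This is a definable condition, under which the integrals vanish. Otherwise define $a_1$ and $g_1\ge1$ on $D$ by the following table.
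\[
\begin{array}{l|l|l}
\text{case}&a_1&g_1\\ \hline
v\le2u& b\,u^{\lambda-1}(v-u)&1+du^\mu\\
v>2u,\ \lambda>0& b\,v^\lambda&1+dv^\mu\\
v>2u,\ \lambda<0& b\,u^\lambda&1+du^\mu\\
v>2u,\ \lambda=0& b&(v/u)(1+du^\mu+dv^\mu)
\end{array}
\]
For every sufficiently small $\delta>0$, direct integration gives constants $c,c_\delta>0$ with
\[
c\,a_1\le\int a\dd t\le\int a\,g^\delta\dd t\le c_\delta\,a_1g_1^\delta .
\]
In the last row we use $\log2\le\log(v/u)\le\delta^{-1}(v/u)^\delta$. Apply the induction hypothesis to $a_1,g_1$, noting that it remains true when $\delta$ is decreased. We obtain $\INT(a,X)=\INT(a_1,X)$ and the required bound.
\end{proof}

We shall integrate by parts with the identity
\begin{equation}\label{eq:ibp}
u\,\e^{\ii\psi}=\partial\Bigl(\frac{u}{\ii\lambda}\,\e^{\ii\psi}\Bigr)-u^*\e^{\ii\psi},
\qquad
u^*=\partial\Bigl(\frac u{\ii\lambda}\Bigr)+u\,\frac{\partial\psi-\lambda}{\lambda},
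\end{equation}
where $\partial$ is a partial derivative and $\lambda$ will be the leading term of $\partial\psi$.

\begin{lem}\label{lem:prim}
Let $G$ be expandable.
\begin{enumerate}
\item The product of $G$ and an elementary function is expandable.
\item For each $N$ and every sufficiently large definable $\rho$, the function $\int_{\rho(x)}^rG(x,u)\dd u$ is $N$-expandable.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A product of elementary functions is elementary. By Fubini's theorem, the product of an $N'$-negligible function and an elementary function with exponent $\alpha$ is $N$-negligible when $N'>N+\re\alpha$.

(2) Suppose first that $G=\int a\dd z$, where $\int|a|\dd z\le C(x)r^{-N-1}$ for $r\ge\rho(x)$. We may assume $N\ge1$. Write $\int_\rho^r=\int_\rho^\infty-\int_r^\infty$. By the Fubini--Tonelli theorem, the first integral lies in $\I(X)$ and the second is $N$-negligible.

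It remains to treat an elementary $G$. After partitioning $X$, either $P=0$, or $P$ has a leading term $p_\beta(x)r^\beta$ with $p_\beta$ nowhere zero. If $P=0$, then $G$ has a primitive which is a sum of elementary functions. Otherwise apply \eqref{eq:ibp} with $\psi=P$ and $\lambda=\beta p_\beta r^{\beta-1}$. The exponents of $r$ in $u^*$ are $\alpha-\beta$ and the numbers $\alpha+\beta'-\beta$, where $\beta'$ runs over the other exponents of $P$. After finitely many repetitions, $G$ is therefore the derivative of a sum of elementary functions, plus an $(N+1)$-negligible function. Finally, the value of an elementary function at $r=\rho(x)$ lies in $\I(X)$.
\end{proof}

\section{Preparation of generators}\label{s:gen}

In this section and the next two, $\St$ is natural.

Let $\p$ be an ultrafilter of definable subsets of $X\times\RR\times\RR^n$ which contains $\Omega\times\RR^n$ for every tail $\Omega$. A property holds \emph{near $\p$} if it holds on some member of $\p$, and two functions have the same \emph{germ} if they agree near $\p$. The germs of definable functions form an elementary extension
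\[
M=\RR\langle x,r,z\rangle
\]
of $\St$, generated by the coordinates. The element $r$ is larger than every element of $\kk_0=\RR\langle x\rangle$.

In this section we assume that every element of $M$ is bounded by a power of $r$. Then $\kk_0\subseteq O$, and by Fact \ref{fact}(3) we can fix a coefficient field $\kk\supseteq\kk_0$. Near $\p$, every generator is bounded by a power of $r$. Logarithms of positive elements of $M$, and generators with data in $\kk$, are bounded by $r$ itself.

\begin{defn}
A germ is \textbf{\emph{small of order $N$}} if, on some $U\in\p$, it is a finite sum of integrals $\int_{[0,1]^q}b(x,r,z,\tau)\dd\tau$, where $q\ge0$ and $b$ is a generator with $|b|\le r^{-N}$ on $U\times[0,1]^q$.

Let $L$ be an elementary substructure of $M$ and let $t\in M$ be positive. A \textbf{\emph{term}} is a germ $b\,t^\gamma(\log t)^\ell$, where $b$ is a generator with data in $L$, $\gamma\in\Lambda$ and $\ell\in\NN$.
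\end{defn}

\begin{prop}[Preparation]\label{prop:prep}
Let $M=L\langle t\rangle$, with $\kk\subseteq L$ and $t\notin L$. Let $a$ be a generator and $N\in\NN$. After replacing $t$ by $|t-c|$ for some $c\in L$, we have
\[
a=\e^{\ii\psi}(u_1+\dots+u_l)+S,\qquad \psi=\sum_\beta d_\beta t^\beta .
\]
Here the $u_j$ are terms and $S$ is small of order $N$. The sum $\psi$ is finite and possibly empty, with $d_\beta\in L^\times$ and $\beta\in K\setminus\{0\}$, and its summands have pairwise distinct positive degrees. If $L=\kk$ and $t=r$, one can take $c=0$.
\end{prop}

\begin{proof}
We may assume that $h\neq0$ in $M$. Apply Lemma \ref{lem:prep} to the data of $a$, with a large integer $N_1$ in place of $N$. In this proof, a monomial is an element $c_\beta t^\beta$ with $c_\beta\in L$ and $\beta\in K$.

Consider first $v=e+e'$, where $e$ is a finite sum of monomials of negative degree and $\deg e'<-N_2<0$. Let $\Phi(v)$ be one of $(1+v)^s$, $\log(1+v)$ and $\e^{\ii v}$, with $s\in\Lambda$. In Taylor's formula
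\[
\Phi(v)=\sum_{j<J}\frac{\Phi^{(j)}(0)}{j!}v^j+\int_0^1\frac{(1-\tau)^{J-1}}{(J-1)!}\,v^J\,\Phi^{(J)}(\tau v)\dd\tau ,
\]
the integrand is a generator, and the integral is small of order $N_2$ when $J$ is large. Each $v^j-e^j$ has degree less than $-N_2$. So $\Phi(v)$ is a polynomial in $e$ plus a germ which is small of order $N_2$.

Each $g_j$ and each $f_j$ is of the form $m(1+v)$, where $m=c_\beta t^\beta>0$ is its summand of highest degree and $v$ is as above. We have
\[
m^s=c_\beta^s\,t^{\beta s},\qquad \log m=\log c_\beta+\beta\log t .
\]
Similarly $\phi=\phi_0+\psi+v$, where $\phi_0\in L$ is the summand with $\beta=0$, the sum $\psi$ collects the other summands of positive degree, and $v$ is as above.

Hence each factor of $a\e^{-\ii\psi}$ is a finite sum of terms bounded by $r^\nu$ near $\p$, plus a germ which is small of order $N_1-\nu$. The number $\nu$ depends only on the exponents $s_j$ and on the degrees of $h,g_j,f_j$, and not on $N_1$. Multiplying out gives the result when $N_1$ is large enough.
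\end{proof}

\section{Proof of Theorem \ref{thm:exp}}\label{s:proof}

We use induction on $n$. Fix $N$, and let $\p$, $M$ and $\kk_0$ be as at the beginning of Section \ref{s:gen}. Call a germ $F$ \emph{good} if there is $U\in\p$ such that $F$ is integrable on the fibres $U_{x,r}$ and
\[
(x,r)\longmapsto\int_{U'_{x,r}}F(x,r,z)\dd z
\]
is $N$-expandable for \emph{every} definable $U'\subseteq U$. Good germs form a vector space.

It suffices to prove that $a$ is good for every $\p$. Indeed, the space of ultrafilters is compact, so finitely many of the resulting sets $U$ then cover $\Omega'\times\RR^n$ for some tail $\Omega'$. We replace them by disjoint subsets with the same union and add the integrals.

\medskip
\emph{Step 1: reductions.} Suppose that some $g\in M$ exceeds all powers of $r$, and represent it by a definable function $g\ge1$. By Lemma \ref{lem:bound} and Fact \ref{fact}(2), we have $\int|a|g^\delta\dd z\le r^\nu$ on a tail, for some $\delta,\nu>0$. Choose $j$ with $j\delta\ge N+\nu$. The set $U=\{g>r^j\}$ belongs to $\p$, and $\int_{U_{x,r}}|a|\dd z\le r^{-N}$ on this tail. So $a$ is good. We may therefore assume that every element of $M$ is bounded by a power of $r$, and fix a coefficient field $\kk\supseteq\kk_0$.

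If $z_1,\dots,z_n$ are dependent over $\kk_0\langle r\rangle$, then $\p$ contains a set whose fibres have measure zero, and $a$ is good. So we may assume that $z$ is a basis of $M$ over $\kk_0\langle r\rangle$. Then every member of $\p$ contains a member with open fibres on which any finitely many given definable functions are $C^1$ in $z$.

Any other basis is related to $z$, near $\p$, by a definable family of $C^1$-diffeomorphisms. The change of variables formula turns generators into generators and preserves goodness. We are thus free to change the basis, provided that we multiply by the absolute value of the Jacobian.

\medskip
\emph{Step 2: small germs and derivatives.} The coordinates $z_i$ are bounded by a power of $r$. So $\p$ contains a set whose fibres have volume at most $r^\nu$, for some $\nu$. Every germ which is small of order $N+\nu$ is then good, since its integrals are $N$-negligible.

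If $n\ge1$ and $G$ is a generator, then $\partial G/\partial z_n$ is good. To see this, choose $V\in\p$ with open fibres, on which the data of $G$ are $C^1$ in $z$, and on which $z$, $G$ and $\partial G/\partial z_n$ are bounded by a power of $r$. The distance from $z$ to the complement of $V_{x,r}$ is a positive element of $M$. So it is bounded below by a power of $r$ on some $U\in\p$ contained in $V$. The closure of $U_{x,r}$ then lies in $V_{x,r}$.

Given a definable $U'\subseteq U$, decompose it into cells and integrate first in $z_n$. The integral of $\partial G/\partial z_n$ becomes a finite sum of integrals
\[
\pm\int_{D_{x,r}}G\bigl(x,r,z',\theta(x,r,z')\bigr)\dd z',\qquad z'=(z_1,\dots,z_{n-1}),
\]
with $D$ and $\theta$ definable. For fixed $(x,r)$, the domains and the integrands are bounded. By the induction hypothesis these integrals are expandable.

\medskip
\emph{Step 3: the case $M\ne\kk\langle r\rangle$.} Choose $z$ by extending a basis of $\kk\langle r\rangle$ over $\kk_0\langle r\rangle$. Then $L=\kk_0\langle r,z'\rangle$ contains $\kk$, and $M=L\langle t\rangle$ with $t=z_n$. Apply Proposition \ref{prop:prep} to order $N+\nu$, with $\nu$ as in Step 2. The replacement of $t$ by $|t-c|$ preserves volumes near $\p$, so the remainder $S$ is good. It remains to treat $u\e^{\ii\psi}$, where $u=b\,t^\gamma(\log t)^\ell$. The functions $b$ and $d_\beta$ do not depend on $t$.

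If $\psi=0$, then $u$ is the derivative in $t$ of a sum of terms, and it is good by Step 2.

Otherwise let $d_\beta t^\beta$ be the summand of $\psi$ of highest degree. Choose $\delta>0$ so small that $(d_\beta t^\beta)^{-1}$, and the quotients of the other summands by $d_\beta t^\beta$, have degree less than $-\delta$. Apply \eqref{eq:ibp} with $\partial=\partial/\partial t$ and $\lambda=\beta d_\beta t^{\beta-1}$. Then $u^*$ is a linear combination of terms $m\,b\,t^\gamma(\log t)^{\ell'}$, where $\ell'\le\ell$ and $m$ is one of these elements of degree less than $-\delta$. Repeating, we write $u\e^{\ii\psi}$ as a sum of derivatives of generators, plus a germ which is small of any prescribed order. So it is good by Step 2.

\medskip
\emph{Step 4: the case $M=\kk\langle r\rangle$.} The rank of $M$ over $\kk_0$ is $n+1$ and $r\notin\kk$, so $\kk$ has rank $n$ over $\kk_0$. Take for $z$ a basis of $\kk$ over $\kk_0$. By Proposition \ref{prop:prep} with $L=\kk$ and $t=r$, it suffices to treat $u\e^{\ii\psi}$, where
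\[
u=b(x,z)\,r^\gamma(\log r)^\ell,\qquad \psi=\sum_{\beta>0}d_\beta(x,z)\,r^\beta ,
\]
and $b$ is a generator which does not depend on $r$.

Suppose that some $d_\beta$ is not in $\kk_0$, and take the largest such $\beta$. Change the basis of $\kk$ so that $z_n=d_\beta$. The Jacobian lies in $\kk$, so the form of $u$ is preserved. Now
\[
\frac{\partial\psi}{\partial z_n}=r^\beta+\sum_{\beta'<\beta}\frac{\partial d_{\beta'}}{\partial z_n}\,r^{\beta'} .
\]
Apply \eqref{eq:ibp} with $\partial=\partial/\partial z_n$ and $\lambda=r^\beta$. Near $\p$, the derivative of $b$ is a sum of generators with data in $\kk$. So $u^*$ is a sum of terms in which $\gamma$ is replaced by $\gamma-\beta$ or by $\gamma+\beta'-\beta$. Generators with data in $\kk$ are bounded by $r$. After finitely many repetitions the remaining terms are thus small of any prescribed order, and Step 2 shows that $u\e^{\ii\psi}$ is good.

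\medskip
\emph{Step 5: the stationary terms.} We remain in the situation of Step 4 and suppose that all $d_\beta$ lie in $\kk_0$. When $n=0$, this is the only case that occurs. Now $r^\gamma(\log r)^\ell\e^{\ii\psi}$ is elementary. Choose $U\in\p$ on which $|b|\le r$, $|z|\le r$ and $r\ge2$. By Lemma \ref{lem:prim}(1), it suffices to show that $\int_{U'_{x,r}}b(x,z)\dd z$ is expandable for every definable $U'\subseteq U$.

Decompose $U'$ into cells, with $r$ as the last variable. A graph $r=\theta(x,z)$ has fibres of measure zero over some tail. Indeed, for each $x$ only finitely many level sets of $\theta(x,\cdot)$ have nonempty interior, and their levels are bounded by a definable function of $x$. Ignoring such graphs, the integral is a signed sum of functions
\[
J(x,r)=\int_{\{z\in D_x\,:\,\theta(x,z)<r\}}b(x,z)\dd z,
\]
where $\theta$ is a finite wall of a cell with base $D$. Since $b$ and $z$ do not depend on $r$, we have $|b|\le\theta$ and $|z|\le\theta$ on $D$. In particular these integrals converge absolutely, and $J(x,\rho(x))\in\I(X)$ for every definable $\rho$.

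Partition $D$ and discard the parts whose fibres have measure zero. We may then assume one of the following: either $\theta$ depends only on $x$, or $\theta$ and $n-1$ of the coordinates $z_i$, denoted by $z'$, form a $C^1$ coordinate system on each $D_x$. In the first case $J$ is independent of $r$ on a tail, so it is elementary there. In the second case,
\[
J(x,r)=\int_{u<r}G(x,u)\dd u,\qquad G(x,u)=\int_{\RR^{n-1}}\widetilde b(x,u,z')\dd z',
\]
for a generator $\widetilde b$. By Lemma \ref{lem:bound}, the set of $(x,u)$ for which $\widetilde b(x,u,\cdot)$ is not integrable is definable. Its fibres have measure zero by Fubini's theorem, so they are finite, and the set misses some tail. By the induction hypothesis $G$ is expandable. Since
\[
J(x,r)=J(x,\rho(x))+\int_{\rho(x)}^rG(x,u)\dd u ,
\]
Lemma \ref{lem:prim}(2) shows that $J$ is expandable. This completes the proof of Theorem \ref{thm:exp}. \qed

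\section{Limits and the Fourier--Plancherel transform}\label{s:lim}

To rule out compensation between elementary functions, \cite{CCMRS} and \cite{CCS} use uniform distribution modulo $1$. For our purposes logarithmic means suffice. Put
\[
\mathrm{m}_T(F)=\frac1{\log T}\int_{r_0}^TF(r)\,\frac{\mathrm dr}r .
\]
For $F$ locally bounded at large $r$, the choice of a large $r_0$ does not affect the limits of this mean as $T\to+\infty$.

\begin{lem}\label{lem:mean}
Let $E(r)=\sum_jc_jr^{\alpha_j}(\log r)^{\ell_j}\e^{\ii P_j(r)}$ be a nonempty finite sum, where $c_j\in\CC^\times$, $\re\alpha_j\ge0$, $\ell_j\in\NN$, and each $P_j$ is a real linear combination of positive powers of $r$. If the triples $(\alpha_j,\ell_j,P_j)$ are distinct, then $\liminf_T \mathrm{m}_T(|E|)>0$.
\end{lem}

\begin{proof}
Let $(\sigma,\ell)$ be the lexicographic maximum of the pairs $(\re\alpha_j,\ell_j)$. Then $E=r^\sigma(\log r)^\ell(E_0+o(1))$, where $E_0=\sum c_j\e^{\ii\vartheta_j}$ is summed over the indices attaining the maximum, and $\vartheta_j=(\im\alpha_j)\log r+P_j$. For two different such indices, the derivative of $\vartheta_j-\vartheta_{j'}$ with respect to $\log r$ is eventually monotone and bounded away from zero. By van der Corput's lemma, $\mathrm{m}_T(\e^{\ii(\vartheta_j-\vartheta_{j'})})\to0$. Hence $\mathrm{m}_T(E_0\e^{-\ii\vartheta_j})\to c_j$, and $\liminf \mathrm{m}_T(|E|)\ge|c_j|$.
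\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lim}]
Apply Theorem \ref{thm:exp} with $N=1$. Partition $X$ so that any two of the phases, including the zero phase, either agree for all $x$ or differ for all $x$. Collecting like terms, we get
\[
f(x,r)=g(x)+\sum_jh_j(x)\,r^{\alpha_j}(\log r)^{\ell_j}\e^{\ii P_j(x,r)}+O_x(r^{-\delta}),
\]
with $\delta>0$, $g,h_j\in\I(X)$ and $\re\alpha_j\ge0$. For each $x$, the triples $(\alpha_j,\ell_j,P_j(x,\cdot))$ are distinct and different from $(0,0,0)$. By Lemma \ref{lem:mean}, for $x\in X$ and $c\in\CC$,
\begin{equation}\label{eq:mean}
\liminf_T \mathrm{m}_T\bigl(|f(x,\cdot)-c|\bigr)=0
\quad\Longrightarrow\quad
c=g(x)\text{ and all }h_j(x)=0 .
\end{equation}
The left side holds if $f(x,r)\to c$. Conversely, if all $h_j(x)$ vanish, then $f(x,r)=g(x)+O_x(r^{-\delta})$.
\end{proof}

\begin{cor}[Fourier--Plancherel transform]
Let $f\in\I(X\times\RR^n)$. There is $g\in\I(X\times\RR^n)$ such that, whenever $f(x,\cdot)\in L^2(\RR^n)$, its Fourier--Plancherel transform equals $g(x,\cdot)$ almost everywhere.
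\end{cor}

\begin{proof}
With $B_{x,r}$ as in \eqref{eq:exh}, the function $F(x,\xi,r)=\int_{B_{x,r}}f(x,y)\e^{-2\pi\ii y\cdot\xi}\dd y$ belongs to $\I$. Let $g(x,\xi)$ be attached to $F$ as in the preceding proof. Fix $x$ with $f(x,\cdot)\in L^2$, and let $\widehat f$ be its transform. Then $F(x,\cdot,r)\to\widehat f$ in $L^2$, so
\[
\int \mathrm{m}_T\bigl(|F(x,\xi,\cdot)-\widehat f(\xi)|^2\bigr)\dd\xi\longrightarrow0 .
\]
By Fatou's lemma and the Cauchy--Schwarz inequality, the left side of \eqref{eq:mean} holds for $F(x,\xi,\cdot)$ and $c=\widehat f(\xi)$, for almost every $\xi$. For these $\xi$ we have $\widehat f(\xi)=g(x,\xi)$.
\end{proof}

\begin{cor}[Locus of integrability]
If $f\in\I(X\times\RR)$, then $\INT(f,X)$ is the set of common zeros of finitely many elements of $\I(X)$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:bound}, $|f|$ is bounded by a definable function. So $f(x,\cdot)$ is locally bounded away from finitely many points $\theta_j(x)$, with $\theta_j$ definable. It is integrable if and only if $|F(x,r)|/r$ is integrable near $+\infty$ for each of the functions $F=rf(x,\pm r)$ and $F=r^{-1}f(x,\theta_j(x)\pm1/r)$. By \eqref{eq:mean} and the estimate which follows it, this holds exactly when $F(x,r)\to0$. Apply Proposition \ref{prop:lim}.
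\end{proof}

\section{Two obstructions to stability}\label{s:obstr}

\subsection{Logarithmic phases}

In part (d) of the next proof, a sequence is encoded by one real number through a lacunary cosine. This device is familiar from universal formulae; see \cite{Bos}. We write $\chi(\cdot)$ for the indicator of a condition.

\begin{prop}\label{prop:baire}
Let $\F$ be a system over the semialgebraic sets which is stable under integration and under composition with semialgebraic maps. Suppose that $\F$ contains the semialgebraic functions and the function $u^{\ii t}$ on $(0,+\infty)\times\RR$. Then $\F(\RR^m)$ contains every function of finite Baire class.
\end{prop}

\begin{proof}
We first note that certain limits can be taken in $\F$. If $G\in\F$ and $G(x,\cdot)-g(x)\in L^1(0,+\infty)$ for all $x$, then $g\in\F$, because
\begin{equation}\label{eq:tele}
g(x)=\int_0^1G(x,y)\dd y+\int_0^\infty\bigl(G(x,y+1)-G(x,y)\bigr)\dd y .
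\end{equation}

(a) \emph{Exponentials.} Let $\lambda=g_0+\sum g_j\log f_j$, with $g_j$ and $f_j>0$ semialgebraic. By hypothesis $\e^{\ii\lambda}\in\F$ for every such $\lambda$. Hence $\F$ contains
\[
\e^{-|\lambda|}=\frac1\pi\int_\RR\frac{\e^{\ii t\lambda}}{1+t^2}\dd t
\qquad\text{and}\qquad
\e^{\lambda}=\frac38\int_0^\infty\e^{-|\log u-2\lambda|}\,\frac{\mathrm du}{\sqrt u}.
\]
Applying \eqref{eq:tele} to $G=\e^{y\lambda}\e^{-|y\lambda|}$ gives $\chi(\lambda\ge0)\in\F$. Therefore $\F$ contains, for $t>0$ and for $a,t\in\RR$ respectively,
\[
\frac1{\e^t-1}=\int_1^\infty\frac{\chi(\log w\ge t)}{(w-1)^2}\dd w,
\qquad
\e^{\ii a\e^t}=1+\ii a\int_0^\infty\chi(\log w\le t)\,\e^{\ii aw}\dd w .
\]

(b) \emph{The integer part.} Let $s=\frac32+\ii\tau$. From $|\Gamma(\frac12+\ii\tau)|^2=\pi/\cosh\pi\tau$ we obtain
\[
\zeta(s)=\frac{\cosh\pi\tau}{\pi(s-1)}\int_0^\infty t^{-\frac12-\ii\tau}\e^{-t}\dd t\int_0^\infty\frac{t^{s-1}}{\e^t-1}\dd t .
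\]
So $\tau\mapsto\zeta(s)$ is in $\F$. By Perron's formula, so is
\[
Z(u)=\sum_{j\ge1}\max(u-j,0)=\frac1{2\pi}\int_\RR\frac{\zeta(s)\,u^{s+1}}{s(s+1)}\dd\tau\qquad(u\ge0),
\]
where the integral converges absolutely. For $u\ge0$, the quotient $(y+1)\bigl(Z(u+\frac1{y+1})-Z(u)\bigr)$ equals $\lfloor u\rfloor$ for all large $y$. By \eqref{eq:tele}, $\lfloor u\rfloor\in\F([0,+\infty))$.

(c) \emph{Substitution of integer parts.} For $u,v\ge0$ we have
\[
\chi(v<\lfloor u\rfloor)=\chi(v\le u-1)+\chi(u-1<v<u)\,(\lfloor u\rfloor-\lfloor v\rfloor),
\]
so this function is in $\F$. Let $g(x,v)$ be smooth in $v\in\RR^l$, and suppose that $g$ and all its derivatives in $v$ are in $\F$. Applying the formula $g(\lfloor u\rfloor)=g(0)+\int_0^\infty\chi(v<\lfloor u\rfloor)g'(v)\dd v$ in each variable shows that $g(x,\lfloor u\rfloor)\in\F$. Here $u\in[0,+\infty)^l$, and integer parts are taken coordinatewise.

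(d) \emph{Arbitrary sequences.} Let $(b_k)_{k\ge0}$ be a sequence in $[-1,1]$, and put $\omega_k=\e^{3k^2}$. Every interval of length $(2\pi+1)/\omega_k$ contains a closed interval of length $4^{-k}/\omega_k$ whose points $a$ satisfy
\[
|\cos(a\omega_k)-b_k|\le4^{-k}.
\]
Since $4^{-k}/\omega_k\ge(2\pi+1)/\omega_{k+1}$, some real $a$ satisfies these inequalities for all $k$.

Now let $c\colon\NN^l\to\RR$ be arbitrary. Let $Q\colon\NN^l\times\NN\to\NN$ be an injective polynomial map with $Q(\mathbf n,j)\ge j$, for instance an iterated Cantor pairing. Put $b_{Q(\mathbf n,j)}=2^{-j}c(\mathbf n)$ whenever this number is in $[-1,1]$, and let the other $b_k$ be $0$. For each $\mathbf n$ and all large $j$,
\[
\bigl|2^j\cos\bigl(a\,\e^{3Q(\mathbf n,j)^2}\bigr)-c(\mathbf n)\bigr|\le2^{-j}.
\]
By (a), (c) and \eqref{eq:tele}, the function $c(\lfloor u\rfloor)$ is in $\F$.

(e) \emph{Continuous functions.} Let $f\colon\RR^m\to\RR$ be continuous. Approximate it within $2^{-j}$ on $\{|x|\le j\}$ by a polynomial in $\e^{x_1},\dots,\e^{x_m}$. Taking successive differences gives $f(x)=\sum_j\sum_{\alpha\in\NN^m}c(j,\alpha)\e^{\alpha\cdot x}$, where the inner sums are finite and the outer sum converges absolutely. This is an iterated integral of $c(\lfloor u\rfloor,\lfloor v\rfloor)\e^{\lfloor v\rfloor\cdot x}$, so $f\in\F$.

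(f) \emph{Baire classes.} Suppose that $\F$ contains the functions of class $k$ in all dimensions, and let $f=\lim f_i$ with $f_i$ real of class $k$. Put $g_{i,j}=\max(f_i,\dots,f_{i+j})$, and $g_{i,j}=0$ if an index is negative. Then $f=\lim_i\lim_jg_{i,j}$, and both limits are monotone and finite. Hence
\[
f=\sum_{i\ge0}\sum_{j\ge0}d_{i,j},\qquad d_{i,j}=g_{i,j}-g_{i,j-1}-g_{i-1,j}+g_{i-1,j-1},
\]
where each inner series and the outer series converge absolutely. Let $\varphi\ge0$ be continuous, with support in $[0,1]$ and integral $1$. The function $\sum d_{i,j}(x)\varphi(u-i)\varphi(v-j)$ is of class $k$. Integrating it first in $v$ and then in $u$ gives $f$, so $f\in\F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstr}(1)]
By Fact \ref{fact}(1), $u^{\ii t}=\e^{\ii t\log u}$ is a generator. The smallest stable system containing $\I$ is obtained by repeatedly forming sums, products and integrals, so it is stable under composition with semialgebraic maps. Proposition \ref{prop:baire} applies to it.

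On the other hand, a generator on $\RR^{1+n}$ is continuous on each cell of some decomposition, so it is of Baire class $1$. Truncate its values and the domain of integration. By dominated convergence, the resulting integrals are again of class $1$. So the elements of $\I(\RR)$ are of class at most $2$. The Baire hierarchy is strict, hence $\I$ is not stable.
\end{proof}

\subsection{A polynomially bounded counterexample}

We shall hide a function definable in $\RR_{\exp}$ behind a random series whose exponents accumulate. Integration in one variable will remove the series. Generic functions were used to construct o-minimal structures by Le Gal \cite{LG}. Here o-minimality will be automatic, and genericity will give polynomial boundedness.

Let $(x,u,z)$ range over $B=(0,1)^3$, and put
\[
W(x,u)=u^2\exp\bigl(-xv+\sqrt v\bigr),\qquad v=1-\log u .
\]
For $n\ge1$ let $\alpha_n=1-2^{-n}$ and $\delta_n=2^{-n-1}/n$, so that $\alpha_n+n\delta_n=\alpha_{n+1}$. Let $E_n$ be the space of functions
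\[
u^{\alpha_n}P(x,u^{\delta_n},z),
\]
where $P$ is a real polynomial of degree less than $n$ in each of its first two variables, of degree at most $2n$ in $z$, and with $\int_0^1P\dd z=0$. These functions are semialgebraic. Choose $m_n\in E_n$ at random, independently, and uniformly among the elements whose coefficients have $\ell^1$-norm at most $2^{-n^2}$. Put
\[
H=W+\sum_{n\ge1}m_n .
\]
The sum is a generalized power series with well-ordered support in each variable, and it converges normally on the polydisc of radius $2$. So $H$ is a smooth function on $B$ definable in $\RR_{\an^*,\exp}$, which is o-minimal by \cite{DS00}. Moreover,
\begin{equation}\label{eq:W}
\int_0^1H(x,u,z)\dd z=W(x,u).
\end{equation}

For $p=(p_1,\dots,p_d)\in B^d$, let $j^kF(p)$ be the list of the derivatives of $F$ of order at most $k$ at the points $p_i$.

\begin{lem}\label{lem:interp}
Let $n\ge d(k+2)$ and $H_n=W+\sum_{j>n}m_j$. For every $p\in B^d$ there is $\mu_p\in E_n$, bounded independently of $p$, such that $j^{k+1}\mu_p(p)=j^{k+1}H_n(p)$. If the $p_i$ are distinct, the linear map $\mu\mapsto j^k\mu(p)$ is surjective on $E_n$.
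\end{lem}

\begin{proof}
Regard $F=u^{-\alpha_n}H_n$ as a function of $(x,s,z)$, where $s=u^{\delta_n}$. Every derivative $\partial_x^a(s\partial_s)^b\partial_z^cF$ is $O(s^n)$. So $\partial_x^a\partial_s^b\partial_z^cF$ is bounded for $b\le n$.

In each of the three variables choose $n$ nodes, among which the corresponding coordinate of each $p_i$ is repeated $k+2$ times. Let $P_0$ be the tensor product Hermite interpolant of $F$. It has degree less than $n$ in each variable and the same $(k+1)$-jets as $F$ at the points $p_i$. Its coefficients in Newton's form are mixed divided differences of $F$, so they are bounded independently of $p$.

Let $q(z)=\prod(z-z_i)^2$, the product being over the $n$ nodes in $z$. By compactness, $\int_0^1q$ has a positive lower bound depending only on $n$. The polynomial
\[
P=P_0-\frac{q}{\int_0^1q\dd z}\int_0^1P_0\dd z
\]
has the same jets as $P_0$, has bounded coefficients, and has mean zero in $z$. It defines $\mu_p$. For surjectivity, apply the same construction to a polynomial $F$ with prescribed jets.
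\end{proof}

For a semialgebraic set $Z$, put
\[
Y_Z=\{y\in\RR^N:\ (y,p,j^kH(p))\in Z\ \text{for some }p\in B^d\}.
\]
We call these sets, for all $N,d,k$ and $Z$, the \emph{$H$-sets}. They are stable under finite unions, finite intersections, products and projections. The first half of the next proof is the microlocal Bertini--Sard argument; compare \cite[Chapter 8]{KS}.

\begin{lem}\label{lem:generic}
Fix $Z$, an integer $n\ge d(k+2)$, and the $m_j$ for $j\ne n$. There is a semialgebraic set $\Sigma\subseteq\RR^N$ with empty interior such that, for every $y_0\notin\Sigma$, the set
\[
\{m_n\in E_n:\ Y_Z\text{ has empty interior and }y_0\in\overline{Y_Z}\}
\]
has measure zero.
\end{lem}

\begin{proof}
Splitting $Y_Z$ into finitely many $H$-sets, we may assume that the points $p_i$ are distinct on $Z$, and that $Z$ is a $C^1$ manifold. The function $H^-=\sum_{j<n}m_j$ is semialgebraic, and so is the map
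\[
\Phi(y,p,\mu)=\bigl(y,p,j^k(H^-+\mu)(p)\bigr),\qquad \mu\in E_n .
\]
Let $\mathcal L$ be the set of $(y,\mu,\xi,\ell)\in T^*(\RR^N\times E_n)$ with the following property: there are $p$ with $\Phi(y,p,\mu)\in Z$, and a covector $\eta$ conormal to $Z$ at that point, such that
\[
\Phi^*\eta=\xi\dd y+\ell\dd\mu .
\]
The set $\mathcal L$ is semialgebraic. The form $\omega=\xi\dd y+\ell\dd\mu$ vanishes on every semialgebraic $C^1$ manifold contained in $\mathcal L$. Indeed, on a dense open part of such a manifold we can choose $p$ as a $C^1$ function. Then $\Phi$ takes its values in $Z$, so $\eta$ annihilates its differential. By Whitney's condition (a), $\omega$ also vanishes on every semialgebraic $C^1$ manifold contained in $\overline{\mathcal L}$. Put
\[
\Sigma=\{y:\ (y,\mu,\xi,0)\in\overline{\mathcal L}\text{ for some $\mu$ and some }\xi\ne0\}.
\]
If $\Sigma$ had nonempty interior, we could choose $\mu$ and $\xi$ as semialgebraic $C^1$ functions of $y$ on an open set. On their graph $\omega$ would equal $\xi\dd y\ne0$. So $\Sigma$ has empty interior.

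Suppose that the set in the statement has positive measure for some $y_0$. We must show that $y_0\in\Sigma$. The set is definable in $\RR_{\an^*,\exp}$, so it contains an open box $V$. Write $m$ for $m_n$. After shrinking $V$, definable choice gives definable $C^1$ maps $y(m,\tau)$ and $p(m,\tau)$ on some $V\times(0,\tau_0)$, such that
\begin{equation}\label{eq:inZ}
(y,p,j^kH(p))\in Z,\qquad|y-y_0|<\tau .
\end{equation}
Each entry of $\partial y/\partial m$ has a limit in $[-\infty,+\infty]$ as $\tau\to0$. If this limit were nonzero on an open set, the entry would be bounded away from zero on a smaller product $V'\times(0,\tau_1)$. This contradicts $|y-y_0|<\tau$. So we can fix $m\in V$ at which $\partial y/\partial m\to0$.

Since $Y_Z$ has empty interior, the map $p'\mapsto(y,p',j^kH(p'))$ is not transverse to $Z$ at $p$, by the implicit function theorem. So there is a nonzero covector $\eta=(\xi,\pi,\lambda)$, conormal to $Z$, with
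\begin{equation}\label{eq:conormal}
\pi+\lambda\circ D(j^kH)(p)=0 .
\end{equation}
Define a linear form on $E_n$ by $\ell(\mu)=\lambda(j^k\mu(p))$. Differentiate the first relation of \eqref{eq:inZ} with respect to $m$ and apply $\eta$. In view of \eqref{eq:conormal}, this gives
\[
\xi\circ\frac{\partial y}{\partial m}+\ell=0 .
\]
If $\xi=0$, then $\ell=0$, so $\lambda=0$ by Lemma \ref{lem:interp}, and $\pi=0$ by \eqref{eq:conormal}. This is impossible, so we may normalize $|\xi|=1$. Then $\ell\to0$ as $\tau\to0$.

Let $\mu=m+\mu_p$, with $\mu_p$ from Lemma \ref{lem:interp}. The functions $H$ and $H^-+\mu$ have the same $(k+1)$-jets at $p$. Conditions \eqref{eq:inZ} and \eqref{eq:conormal} involve only these jets, so $(y,\mu,\xi,\ell)\in\mathcal L$. As $\tau\to0$, the element $\mu$ stays bounded. Passing to a subsequence gives a point $(y_0,\mu_0,\xi_0,0)\in\overline{\mathcal L}$ with $|\xi_0|=1$. Hence $y_0\in\Sigma$.
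\end{proof}

To pass from $H$-sets to arbitrary definable sets we use the approximation theorem behind Wilkie's theorem of the complement \cite[Section 3]{Wi}. We need the form given by Berarducci and Servi \cite{BS}, which specifies the approximating maps.

\begin{fact}\label{fact:wilkie}
Let $G\colon\RR^3\to\RR$ be smooth, with $(\RR,+,\cdot,G)$ o-minimal. Let $A\subseteq\RR^2$ be compact, definable in this structure, and with empty interior. Then there are $l\ge1$ and finitely many maps $F_i\colon\RR^2\times\RR^{l-1}\to\RR^l$ with the following properties.
\begin{enumerate}
\item Their components are obtained from $G$, real polynomials and the functions $(1+|\cdot|^2)^{-1}$ by composition and partial differentiation.
\item Let $\varepsilon_0>0$, and let $\varepsilon_1,\dots,\varepsilon_l>0$ each be sufficiently small in terms of the preceding ones. Then every point of $A$ is within $\varepsilon_0$ of the set
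\[
\bigcup_i\{y\in\RR^2:\ F_i(y,w)=(\varepsilon_1,\dots,\varepsilon_l)\text{ for some }w\}.
\]
\end{enumerate}
\end{fact}

\begin{prop}\label{prop:pb}
Almost surely, the o-minimal structure $(\RR,+,\cdot,H)$ is polynomially bounded.
\end{prop}

\begin{proof}
Let $A$ be the graph of $\exp$ over $[0,1]$. For every $D\ge1$, the set $A^D$ is Zariski dense in $\RR^{2D}$, so it lies in no semialgebraic set with empty interior. For fixed $Z$, with $N=2D$, consider the event
\begin{equation}\label{eq:event}
Y_Z\text{ has empty interior and }A^D\subseteq\overline{Y_Z}.
\end{equation}
It is Borel. Indeed, the set of pairs $((m_n)_n,y)$ with $y\in Y_Z$ is $\sigma$-compact, and by o-minimality $Y_Z$ has empty interior exactly when every rational ball contains a rational point outside it. By Lemma \ref{lem:generic} and Fubini's theorem, the event has probability zero. So, almost surely, \eqref{eq:event} fails for all $D$ and all of the countably many $Z$ defined over $\QQ$. Fix such an $H$.

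Suppose that the structure is not polynomially bounded. Then $A$ is definable in it, by Fact \ref{fact}(1). Let $G$ be the composition of $H$ with a Nash diffeomorphism $\RR^3\to B$ defined over $\QQ$, and apply Fact \ref{fact:wilkie}. Replace the real coefficients occurring in the $F_i$ by variables $c\in\RR^q$. Let $S_{c,\varepsilon}$ be the set of $y\in\RR^2$ such that, for some $i$ and $w$, the map $F_{i,c}$ takes the value $\varepsilon\in\RR^l$ at $(y,w)$ and has rank $l$ there. Every $S_{c,\varepsilon}$ has dimension at most $1$.

For each $\varepsilon_0$, the tuples $\varepsilon$ for which the approximation in Fact \ref{fact:wilkie}(2) holds form a definable set of dimension $l$. By Sard's theorem, this set contains a common regular value of the $F_i$. So every point of $A$ is within $\varepsilon_0$ of one and the same set $S_{c,\varepsilon}$. Hence the closure of
\[
Y=\bigcup_{c,\varepsilon}(S_{c,\varepsilon})^D
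\]
contains $A^D$. If $D>q+l$, then $\dim Y\le q+l+D<2D$. Finally, the description of the $F_i$ shows that $Y=Y_Z$ for some $Z$ defined over $\QQ$. This contradicts the choice of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstr}(2)]
By Proposition \ref{prop:pb}, choose $H$ so that $\St=(\RR,+,\cdot,H)$ is polynomially bounded. By \eqref{eq:W}, the function $u^{-3}W(x,u)$ belongs to $\I((0,1)^2)$. It is integrable in $u$ for every $x\in(0,1)$, with integral
\[
F(x)=\int_1^\infty\e^{-xv+\sqrt v}\dd v .
\]
For $x\le\frac12$, restricting to the interval of length $1$ which starts at $v=1/(4x^2)$ gives $F(x)\ge\e^{1/(4x)-1}$. By Lemma \ref{lem:bound}, every element of $\I((0,1))$ is bounded by a definable function, hence by a power of $1/x$ near $0$. Therefore $F\notin\I((0,1))$.
\end{proof}

\end{document}
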